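\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{parskip}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\bC}{\overline{\mathcal C}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}

\newenvironment{proof}[1][Proof]{\par\noindent{\em #1}. }{\hfill$\square$\par\medskip}
\newtheorem{propo}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{theo}{Theorem}

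\begin{document}

\title{Representations of the symplectic group\\ in characteristic $p$ obtained by reduction\\ of quantum representations\\ of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A simple algebraic group $H$ of adjoint type and a root of unity of prime order $p$ give rise to the Witten--Reshetikhin--Turaev representations of the mapping class group of genus $n$. We determine their reductions modulo $p$ for all $H$, $p$, $n$ and every colour of one boundary component. For a suitable lattice the reduction factors through $Sp_{2n}(p)$ and extends to a rational representation of the algebraic group $Sp_{2n}$. We obtain a closed formula for its character, which refines the Verlinde formula, and a branching rule.

The case $H=PGL_2$ is due to Gilmer and Masbaum. The representations of dimensions $(p^n\pm1)/2$ studied by Zalesskii and Suprunenko correspond to a one-dimensional torus in place of $H$.
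\end{abstract}

Zalesskii and Suprunenko \cite{ZS} proved that the complex Weil representations of $Sp_{2n}(p)$ reduce modulo $p$ to two irreducible representations of the algebraic group $Sp_{2n}$. From this they found the dimensions, weight multiplicities and branching of the latter. Gilmer and Masbaum \cite{GM1,GM2} discovered a second family of complex representations whose reductions are governed by $Sp_{2n}$, namely the $SO(3)$ quantum representations of mapping class groups. The Weil representation is also a quantum representation, with abelian gauge group. In this paper we show that the phenomenon occurs for every simple gauge group, and we identify the resulting modules.

Let $P$ be the algebraic closure of $\mathbb F_p$ and $G_n=Sp_{2n}(P)$. Let $\Gamma_n$ be the mapping class group of an oriented surface of genus $n\geq1$ with one boundary component. Its action on homology gives a surjection $\Gamma_n\to Sp_{2n}(p)$. Let $H$ be a simple algebraic group of adjoint type over $P$, with rank $r$, root system $\Phi$ and Coxeter number $h$. Denote by $C$ the set of dominant weights $\lam\in\mathbb Z\Phi$ such that $\langle\lam+\rho,\alpha^\vee\rangle<p$ for all $\alpha\in\Phi$. We assume that $p>h+1$; otherwise $C$ contains no non-zero weight.

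Fix a primitive $p$th root of unity $\zeta$. For $\lam\in C$, let $Z_n(\lam)$ be the quantum representation of $\Gamma_n$ attached to $H$ and $\zeta$, with boundary colour $\lam$. It is a projective representation; the operators of the standard Dehn twists are recalled in (IV) below. We consider it over the fraction field $K$ of the ring $R$ obtained from the Witt vectors of $P$ by adjoining $\pi=\sqrt{\zeta-1}$. Thus $R$ is a discrete valuation ring with $R/\pi R=P$.

Let $\mathcal T$ be a set of representatives of the Weyl group orbits of regular elements of order $p$ in a maximal torus of the complex adjoint group of the same type as $H$. Let $\chi_\lam$ be the Weyl character. For $t\in\mathcal T$, set
$$
D=pr-\dim H,\qquad J(t)=\prod_{\alpha\in\Phi}(1-\alpha(t)),\qquad
\Theta(z,t)=\frac{z^{-D/2}\,(1-z^p)^r}{\det(1-z\Ad t)}.
$$
The number $D$ is even, and $\Theta$ will turn out to be a Laurent polynomial in $z$. We write $z_1^{\pm1},\ldots,z_n^{\pm1}$ for the eigenvalues of an element of the diagonal torus of $G_n$.

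\begin{theo}
There exist rational $G_n$-modules $W_n(\lam)$ $(n\geq1,\ \lam\in C)$ with the following properties.

$(A)$ The character of $W_n(\lam)$ is
$$
\ch W_n(\lam)=p^{-r}\sum_{t\in\mathcal T}J(t)\,\overline{\chi_\lam(t)}\,\prod_{j=1}^n\Theta(z_j,t).
$$
In particular, its dimension is the Verlinde number $\sum_{t}\bigl(p^r/J(t)\bigr)^{n-1}\overline{\chi_\lam(t)}$.

$(B)$ For $0<k<n$, the restriction of $W_n(\lam)$ to $G_k\times G_{n-k}$ is the direct sum of the modules $W_k(\mu)\otimes W_{n-k}(\nu)$ $(\mu,\nu\in C)$, taken with the fusion multiplicities $N_{\mu\nu}^\lam$.

$(C)$ The space $Z_n(\lam)$ contains an $R$-lattice, stable under the standard Dehn twists, whose reduction modulo $\pi$ is $W_n(\lam)$. On this reduction every twist acts as its image in $Sp_{2n}(p)\subset G_n$.
\end{theo}

For a one-dimensional torus and $\lam=0$, the right-hand side of $(A)$ becomes $\prod_j(z_j^{(p-1)/2}+\cdots+z_j^{(1-p)/2})$. This is the character of the sum of the two modules of \cite{ZS}. For $H=PGL_2$, the reduction was determined in \cite{GM1,GM2} by skein calculations in an explicit basis; it has at most two composition factors. For other groups, invariant lattices were obtained by Chen and Le \cite{CL}, but to our knowledge their reductions have not been described.

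We use no bases. We rescale the Hopf algebra underlying the quantum representations so that it becomes self-dual over $R$, and show that its reduction is the symmetric algebra of $\mathrm{Lie}\,H$ in the Verlinde category. The Dehn twists then normalize a Weyl algebra, just as the symplectic group normalizes the Heisenberg group in the usual construction of the Weil representation. Rescaling by a square root of the deformation parameter is modelled on the core subalgebras of Habiro and Le \cite{HL}. That function algebras of group schemes in Verlinde categories are built from symmetric algebras is a theme of Venkatesh \cite{V}.

\bigskip
{\large Notation and some known facts}.

(I) Normalize the invariant form on weights by $(\alpha,\alpha)=2$ for short roots, and set $\kappa_\lam=(\lam,\lam+2\rho)$. Consider the tilting modules with weights in $\mathbb Z\Phi$ for Lusztig's quantum group over $R$ at $q=\zeta$. Factor out the morphisms that pass through sums of indecomposable tilting modules with highest weights outside $C$. The result is an $R$-linear ribbon category $\cC_R$, see \cite{AP,EG}. Its objects are direct sums of objects $V_\lam$ $(\lam\in C)$, where $\Hom(V_\lam,V_\mu)$ is $R$ for $\lam=\mu$ and $0$ otherwise. The twist $\theta$ acts on $V_\lam$ as $\zeta^{\kappa_\lam}$. We denote the braiding by $c$ and the unit object by $\one$.

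The category $\cC_R\otimes K$ is modular \cite{Br,Le}. The category $\bC=\cC_R\otimes P$ is the analogous quotient of the category of tilting $H$-modules. It is the symmetric fusion category $\Ver_p(H)$ of \cite{GeM}. A bar will denote reduction modulo $\pi$.

An object $X$ is determined by the modules $\Hom(V_\lam,X)$. Lattices, sums, images and kernels are understood componentwise, and the length of $X$ is the sum of the ranks of these modules. Formulae written with elements are abbreviations for identities between morphisms.

Since $p>h+1$, the highest root lies in $C$. So $\g=\mathrm{Lie}\,H$ is a simple object of $\bC$. Its action on tilting modules descends to morphisms $a_X:\g\otimes X\to X$, natural in $X\in\bC$. Let $e_i,e^i$ be dual bases of $\g$ for the invariant form whose Casimir element acts on $V_\lam$ as $\kappa_\lam$. On a summand $V_\nu$ of $V_\lam\otimes V_\mu$, the double braiding equals $\zeta^{\kappa_\nu-\kappa_\lam-\kappa_\mu}$. As $\zeta=1+\pi^2$, we obtain for all $X,Y\in\cC_R$
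\begin{equation}\label{e1}
c_{Y,X}c_{X,Y}\equiv1\pmod{\pi^2},\qquad
\overline{\pi^{-2}(c_{Y,X}c_{X,Y}-1)}=2\sum_ie_i\otimes e^i .
\end{equation}
We denote by $\langle\ ,\ \rangle$ the above form on $\g$ multiplied by $-2$.

(II) Tilting modules span the character ring of $H$. Hence each finite-dimensional $H$-module $M$ has a class $[M]$ in the Grothendieck ring of $\bC$. For $t\in\mathcal T$, the value of the character of $M$ at $t$ depends only on $[M]$. We denote the value of an object $X\in\bC$ by $X(t)$. The alternating sums of characters of the group $\mathbb Z\Phi/p\mathbb Z\Phi$ satisfy the usual orthogonality relations, which give
\begin{equation}\label{e2}
\dim\Hom(V_\lam,X)=p^{-r}\sum_{t\in\mathcal T}J(t)\overline{\chi_\lam(t)}X(t),
\qquad \sum_{\lam\in C}|\chi_\lam(t)|^2=\frac{p^r}{J(t)} .
\end{equation}

(III) Let $\Ver_p=\Ver_p(SL_2)$. Its simple objects $L_1,\ldots,L_{p-1}$ are the images of the simple modules of dimensions $1,\ldots,p-1$. In $\Ver_p$ we have $\Sym^jL_d=0$ for $d\geq2$ and $j>p-d$, see \cite{EOV}. Restriction to a principal $SL_2$ induces an exact faithful symmetric tensor functor $F:\bC\to\Ver_p$, see \cite{CEO}.

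(IV) The object $\cL=\bigoplus_{\lam\in C}V_\lam^*\otimes V_\lam$ is the coend of $\cC_R$, with canonical morphisms $i_X:X^*\otimes X\to\cL$. It is a Hopf algebra in $\cC_R$ \cite{Ly}, with unit $i_\one$ and
\begin{gather*}
m(i_X\otimes i_Y)=i_{Y\otimes X}(1\otimes c_{X,Y^*\otimes Y}),\\
\Delta i_X=(i_X\otimes i_X)(1\otimes{\rm coev}_X\otimes1),\qquad \ep i_X=\ev_X .
\end{gather*}
It carries a Hopf pairing $\om:\cL\otimes\cL\to\one$ and an automorphism $T$, given by
\begin{gather*}
\om(i_X\otimes i_Y)=(\ev_X\otimes\ev_Y)(1\otimes c_{Y^*,X}c_{X,Y^*}\otimes1),\\
Ti_X=i_X(1\otimes\theta_X).
\end{gather*}
Modularity means that $\om$ is non-degenerate over $K$. The definitions and the equality $\theta_{Y\otimes X}^{-1}c_{X,Y}=c_{Y,X}^{-1}(\theta_X^{-1}\otimes\theta_Y^{-1})$ imply
\begin{equation}\label{e3}
T^{-1}=(1\otimes\sigma)\Delta,\qquad \sigma m=\om(T^{-1}\otimes T^{-1}),\qquad\text{where }\sigma=\ep T^{-1}.
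\end{equation}
Let $\Lambda:\one\to\cL\otimes K$ be a non-zero two-sided integral; it is unique up to a scalar. Set
$$
S=(\om\otimes1)(1\otimes\Delta\Lambda),\qquad \Omega=(1\otimes\om\otimes1)(\Delta\otimes\Delta).
$$

The group $\Gamma_n$ is generated by the Dehn twists about the standard curves $\alpha_j,\beta_j$ $(j\leq n)$ and $\gamma_j$ $(j<n)$. The classes of the $\alpha_j,\beta_j$ form a symplectic basis of the homology, and $\gamma_j$ is homologous to $\alpha_j-\alpha_{j+1}$. The quantum representation is $Z_n(\lam)=\Hom(V_\lam,\cL^{\otimes n})\otimes K$, and the three kinds of twists act on it through the automorphisms
\begin{equation}\label{e4}
T_j,\qquad S_jT_jS_j^{-1},\qquad \Omega_{j,j+1}T_jT_{j+1}
\end{equation}
of $\cL^{\otimes n}\otimes K$, see \cite{Ly,DR}. The subscripts indicate tensor factors. The last operator is induced by $\theta_{X\otimes Y^*}$. So each operator in (\ref{e4}) has order dividing $p$.

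\medskip
We first study the symmetric algebra of $\g$ inside $\bC$.

\begin{lemma}\label{l1}
Let $X\in\bC$ and $a_X=0$. Then $X$ is a direct sum of copies of $\one$.
\end{lemma}

\begin{proof}
We may assume that $X=V_\lam$. The Harish-Chandra centre $U(\g)^H$ is generated by the symmetrizations of homogeneous invariants of positive degrees $d\leq h<p$, see \cite[\S9]{J}. Such a generator is the image of an invariant tensor in $\g^{\otimes d}$. Hence the scalar by which it acts on $V_\lam$ is an endomorphism that factors through $a_{V_\lam}$, and this scalar is zero.

So $\lam$ and $0$ have the same central character, that is, $\lam+\rho-w\rho$ is $p$ times a weight for some $w$ in the Weyl group. This element lies in $\mathbb Z\Phi$, and the index of $\mathbb Z\Phi$ in the weight lattice is prime to $p$. Therefore it lies in $p\mathbb Z\Phi$. Thus $\lam$ and $0$ are linked under the affine Weyl group. Both lie in the lowest alcove, so $\lam=0$.
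\end{proof}

Let $\cB=\bigoplus_j\cB^j$ be the symmetric algebra of $\g$ {\em formed in the category} $\bC$. It is a Hopf algebra with $\g$ primitive, and $\langle\ ,\ \rangle$ extends to a Hopf pairing on it. For $u\in\g$, let $x_u$ be the multiplication by $u$ and $\partial_u=(\langle u,\cdot\rangle\otimes1)\Delta$. The operators $x_u$ and $\partial_u$ are adjoint, and
\begin{equation}\label{e5}
[x_u,x_v]=[\partial_u,\partial_v]=0,\qquad[\partial_u,x_v]=\langle u,v\rangle .
\end{equation}
Fix a primitive complex $p$th root of unity $\xi$, and let $t_0$ be the image of ${\rm diag}(\xi,\xi^{-1})$ in the principal $SL_2$. This element is regular of order $p$.

\begin{lemma}\label{l2}
$(a)$ The algebra $\cB$ has finite length and top degree $D$, and its pairing is non-degenerate. Moreover, $\sum_j\cB^j(t_0)z^j=z^{D/2}\Theta(z,t_0)$.

$(b)$ Let $N$ be a direct sum of objects of $\bC$ with morphisms $x,\partial:\g\otimes N\to N$ satisfying {\rm(\ref{e5})}. Let $N_0$ be the largest subobject killed by $\partial$. Then the map $\cB\otimes N_0\to N$ defined by $x$ is an isomorphism.
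\end{lemma}

\begin{proof}
$(a)$ On the principal $SL_2$, the character of $\g$ is a sum of $r$ Weyl characters. Their dimensions are $d=2m+1$, where $m$ runs over the exponents, so $3\leq d\leq2p-5$. The class of such a character in $\Ver_p$ is $[L_d]$, $0$ or $-[L_{2p-d}]$ according as $d<p$, $d=p$ or $d>p$. Hence $F\g$ is a sum of objects $L_d$ with $d$ odd and $3\leq d<p$.

By (III), $\Sym L_d$ is concentrated in degrees at most $p-d$. In these degrees the symmetrizer is an invertible multiple of a projector. So the pairing between $\Sym L_d$ and $\Sym L_d^*$ is non-degenerate. Symmetric algebras and their pairings take direct sums to tensor products, and $F$ is exact and faithful. Hence $\cB$ has finite length and its pairing is non-degenerate.

For odd $d$, set
$$f_d(z)=(1-z^p)\prod_{i=0}^{d-1}(1-z\xi^{d-1-2i})^{-1}.$$
If $d<p$, this is a polynomial of degree $p-d$. In degrees below $p$ it agrees with the generating series for the traces of ${\rm diag}(\xi,\xi^{-1})$ on the ordinary symmetric powers. So $f_d$ is the corresponding series for $\Sym L_d$. Further, $f_p=1$, and $f_df_{2p-d}=1$ for $p<d<2p$. It follows that the series for $F\cB$ is the product of the $f_{2m+1}$ over all exponents. This product is $(1-z^p)^r/\det(1-z\Ad t_0)$. Likewise the top degree of $\cB$ is $\sum_m(p-2m-1)=D$.

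$(b)$ Let $\mathcal A$ be the algebra defined by (\ref{e5}). Writing the $x$'s to the left of the $\partial$'s gives an epimorphism $\cB\otimes\cB\to\mathcal A$. Compose it with the action map $\mathcal A\to\underline{\rm End}(\cB)=\cB\otimes\cB^*$. The composite sends $\cB\otimes\cB^j$ into $\bigoplus_{i\geq j}\cB\otimes(\cB^i)^*$, and its component with $i=j$ is an isomorphism by $(a)$. Hence $\mathcal A\cong\underline{\rm End}(\cB)$. Every module over this algebra has the form $\cB\otimes M$. By $(a)$ again, the largest subobject of $\cB\otimes M$ killed by $\partial$ is $\one\otimes M$.
\end{proof}

In degrees $j\geq p$, the object $\cB^j$ is not obtained directly from the ordinary symmetric power $S^j\g$. The next lemma relates them.

\begin{lemma}\label{l3}
For every $t\in\mathcal T$ we have $\sum_j\cB^j(t)z^j=z^{D/2}\Theta(z,t)$. Consequently, $\cB\cong\overline\cL$ as objects of $\bC$.
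\end{lemma}

\begin{proof}
The bounded derived category of finite-dimensional $H$-modules is equivalent to the bounded homotopy category of tilting modules, compatibly with tensor products. Pass from tilting modules to $\bC$ and take cohomology. This gives a symmetric monoidal functor $\Pi$ from $H$-modules to $\mathbb Z$-graded objects of $\bC$ (compare \cite{Gr}). The Euler characteristic of $\Pi M$ is $[M]$. The action of $\g$ is natural on all $H$-modules, so $\Pi$ takes the action map of $M$ to $a_{\Pi M}$.

The ordinary symmetric algebra $\bigoplus S^j\g$ carries $H$-equivariant operators $x,\partial$ satisfying (\ref{e5}). Hence so does $N=\bigoplus_j\Pi(S^j\g)$. By Lemma \ref{l2}$(b)$, $N\cong\cB\otimes N_0$, compatibly with the polynomial and cohomological gradings. On the ordinary symmetric algebra, $u\in\g$ acts as a constant multiple of $\sum_ix_{[u,e_i]}\partial_{e^i}$. The same formula then holds on $N$, so $a_{N_0}=0$. By Lemma \ref{l1}, $N_0$ is a sum of copies of $\one$. Taking Euler characteristics, we obtain
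$$\sum_j[S^j\g]z^j=b(z)\sum_j[\cB^j]z^j\qquad\text{with }b(z)\in\mathbb Z[[z]].$$
The value of the left-hand side at $t$ is $\det(1-z\Ad t)^{-1}$. Taking $t=t_0$ and using Lemma \ref{l2}$(a)$, we find $b(z)=(1-z^p)^{-r}$. This proves the first statement.

Letting $z\to1$, we get $\cB(t)=p^r/J(t)$. By the second formula of (\ref{e2}), this equals $\overline\cL(t)$. By the first formula, the two objects are isomorphic.
\end{proof}

The pairing $\om$ is trivial modulo $\pi$, so the lattice $\cL$ is unsuitable for reduction. We enlarge it. Let $\cI$ be the kernel of $\ep$, so that $\cL=\one\oplus\cI$. Let $\cM$ be the $R$-subalgebra of $\cL\otimes K$ generated by $\pi^{-1}\cI$.

\begin{propo}\label{p1}
The algebra $\cM$ is a lattice, and $\Delta$, $\ep$, $\om$ are integral on it. There is an isomorphism of bialgebras $\overline\cM\cong\cB$ which takes $\overline\om$ to the pairing of $\cB$ and the image of $\pi^{-1}\cI$ onto $\g$. In particular, $\cM$ is self-dual with respect to $\om$.
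\end{propo}

\begin{proof}
Set $\cF=\one\oplus\pi^{-1}\cI$. Then $\cM$ is the union of the increasing lattices $\cF^k$, the images of $\cF^{\otimes k}$ under multiplication. Clearly $\ep$ is integral on $\cM$. For $y\in\cI$ we have $\Delta y-y\otimes1-1\otimes y\in\cI\otimes\cI$. Hence
\begin{equation}\label{e6}
\Delta y-y\otimes1-1\otimes y\in\pi\,(\cF\otimes\cF)\qquad(y\in\pi^{-1}\cI).
\end{equation}
The map $\Delta$ is multiplicative, and the braiding preserves tensor products of lattices. So $\Delta\cF^k\subset\cF^k\otimes\cF^k$ for all $k$.

By (\ref{e1}), $\om\equiv\ep\otimes\ep\pmod{\pi^2}$ on $\cL\otimes\cL$. Also $\om(1,\cdot)=\om(\cdot,1)=\ep$. Thus $\om$ is integral on $\cF\otimes\cF$. The axioms of a Hopf pairing express $\om(m\otimes1)$ and $\om(1\otimes m)$ in terms of $\om\otimes\om$ and $\Delta$. By induction, the first shows that $\om$ is integral on $\cF^k\otimes\cF$, and then the second shows that it is integral on $\cF^k\otimes\cF^l$. Hence $\cM$ lies between $\cL$ and the dual lattice of $\cL$. As $\om$ is non-degenerate over $K$, it follows that $\cM$ is a lattice.

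Let $\mathcal U$ be the tensor algebra of $\overline\cI$, made into a bialgebra with $\overline\cI$ primitive. By (\ref{e6}), the map $y\mapsto\pi^{-1}y$ extends to an epimorphism of bialgebras $\varphi:\mathcal U\to\overline\cM$.

Now define $d:\overline\cL\to\g$ by
$$d\,i_X(f\otimes v)=\sum_if(e_iv)\,e^i\qquad(f\in X^*,\ v\in X).$$
It vanishes on $\one$. It is non-zero, since $a_\g\neq0$ by Lemma \ref{l1}. As $\g$ is simple, $d$ maps $\overline\cI$ onto $\g$. So $d$ extends to an epimorphism of bialgebras $\psi:\mathcal U\to\cB$. Formula (\ref{e1}), applied to $X$ and $Y^*$, gives
$$\overline\om(\varphi y,\varphi y')=\langle dy,dy'\rangle\qquad(y,y'\in\overline\cI).$$
A bialgebra pairing on $\mathcal U$ is determined by its values on pairs of generators. Therefore the pull-back of $\overline\om$ by $\varphi$ coincides with the pull-back of the pairing of $\cB$ by $\psi$.

The radical of this common pairing contains $\ker\varphi$, and it equals $\ker\psi$ by Lemma \ref{l2}$(a)$. So $\psi$ factors through an epimorphism $\overline\cM\to\cB$ that respects the pairings. The lattices $\cM$ and $\cL$ have the same length, which is the length of $\cB$ by Lemma \ref{l3}. Hence this epimorphism is an isomorphism.
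\end{proof}

We identify $\overline\cM$ with $\cB$. We scale $\Lambda$ so that it lies in $\cM$ and $\overline\Lambda\neq0$; this does not change the operators (\ref{e4}).

\begin{lemma}\label{l4}
The operators $T$ and $S$ are automorphisms of $\cM$, and $\Omega$ is an automorphism of $\cM\otimes\cM$. For $u\in\g$, their reductions satisfy
\begin{gather*}
\overline Tx_u=(x_u-\partial_u)\overline T,\qquad \overline T\partial_u=\partial_u\overline T,\\
\overline Sx_u=\partial_u\overline S,\qquad \overline S\partial_u=-x_u\overline S,\\
\overline\Omega(x_u\otimes1)=(x_u\otimes1+1\otimes\partial_u)\overline\Omega,\qquad
\overline\Omega(1\otimes x_u)=(1\otimes x_u+\partial_u\otimes1)\overline\Omega,
\end{gather*}
and $\overline\Omega$ commutes with $\partial_u\otimes1$ and $1\otimes\partial_u$.
\end{lemma}

\begin{proof}
Since $\sigma\equiv\ep\pmod{\pi^2}$ on $\cL$, the form $\sigma$ is integral on $\cF$ and vanishes modulo $\pi$ on $\pi^{-1}\cI$. Suppose that $\sigma$ is integral on $\cF^k$. By the first formula of (\ref{e3}), $T^{-1}$ preserves $\cF^k$. By the second, $\sigma$ is integral on $\cF^{k+1}$. Thus $T^{-1}$ preserves $\cM$, and so does $T$, because $T^p=1$. By Proposition \ref{p1}, the operators $S$ and $\Omega$ are integral. As $\Omega(T\otimes T)$ has finite order, $\Omega$ is an automorphism.

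In the rest of the proof we work in $\cB$ and omit the bars. We repeatedly use
\begin{gather*}
\Delta x_u=(x_u\otimes1+1\otimes x_u)\Delta,\\
\Delta\partial_u=(\partial_u\otimes1)\Delta=(1\otimes\partial_u)\Delta .
\end{gather*}
The second line shows that $T^{-1}=(1\otimes\sigma)\Delta$ and $\Omega$ commute with the operators $\partial_u$. Since $\sigma(u)=0$, we have $T^{-1}u=u$. So (\ref{e3}) gives
$$\sigma(uy)=\om(u,T^{-1}y)=\ep(\partial_uT^{-1}y)=\sigma(\partial_uy).$$
Hence $T^{-1}x_u=(x_u+\partial_u)T^{-1}$, which is equivalent to the stated formula. The formulae for $\Omega$ follow from the two displayed rules for $\Delta$ and the adjointness of $x_u$ and $\partial_u$.

Write $Sy=\om(y,\Lambda_{(1)})\Lambda_{(2)}$. Then $S(uy)=\om(y,\partial_u\Lambda_{(1)})\Lambda_{(2)}=\partial_uSy$. As $\Lambda$ is an integral, $u\Lambda=0$, whence $(x_u\otimes1+1\otimes x_u)\Delta\Lambda=0$. Therefore $S\partial_uy=\om(y,u\Lambda_{(1)})\Lambda_{(2)}=-x_uSy$.

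It follows that the kernel of $S$ on $\cB$ is stable under $x$ and $\partial$. By Lemma \ref{l2}$(b)$, it is either $0$ or $\cB$. Since $S(1)=\Lambda\neq0$, it is $0$. So $S$ is invertible modulo $\pi$, and hence on $\cM$.
\end{proof}

{\bf Proof of the Theorem}. Set $\cW=\cB^{\otimes n}$. Let $E$ be the symplectic space over $P$ with basis $x_1,\ldots,x_n,\partial_1,\ldots,\partial_n$, where $[\partial_i,x_j]=\delta_{ij}$ and $[x_i,x_j]=[\partial_i,\partial_j]=0$. Let $x_j$ and $\partial_j$ act on the $j$th factor of $\cW$. Then each $e\in E$ defines a morphism $e:\g\otimes\cW\to\cW$. We say that an automorphism $f$ of $\cW$ {\em implements} $s\in Sp(E)=G_n$ if $f\circ e=s(e)\circ(1\otimes f)$ for all $e\in E$.

Suppose that $f$ implements the identity. Then it preserves the largest subobject killed by all $\partial_j$, which is $\one$ by Lemma \ref{l2}$(a)$. This subobject generates $\cW$ under the $x_j$, so $f$ is a scalar. The same argument applies after extending scalars to any commutative $P$-algebra.

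By Lemma \ref{l4}, the operators (\ref{e4}) are automorphisms of $\cM^{\otimes n}$. Their reductions implement the transvections $e\mapsto e-[v,e]v$ with
$$v=\partial_j,\qquad v=x_j,\qquad v=\partial_j-\partial_{j+1},$$
respectively. Identify $E$ with the homology of the surface over $P$ by $\alpha_j\mapsto\partial_j$, $\beta_j\mapsto x_j$, with the curves suitably oriented. Then these transvections are the actions of the corresponding Dehn twists on homology. They generate $Sp_{2n}(p)$, so each element of this group is implemented.

The element of the diagonal torus given by $x_j\mapsto z_jx_j$, $\partial_j\mapsto z_j^{-1}\partial_j$ is also implemented. The required automorphism acts on $\cB^{d_1}\otimes\cdots\otimes\cB^{d_n}$ as $z_1^{d_1}\cdots z_n^{d_n}$. The torus and $Sp_{2n}(p)$ together generate every root subgroup. Hence every element of $G_n$ is implemented.

The pairs $(f,s)$ such that $f$ implements $s$ form a closed subgroup scheme of ${\rm Aut}(\cW)\times G_n$, where ${\rm Aut}(\cW)=\prod_\lam GL(\Hom(V_\lam,\cW))$. We have shown that it maps onto $G_n$ with kernel the central subgroup scheme $\mathbb G_m$. So it is a connected reductive group. As $G_n$ is simply connected, its derived subgroup maps isomorphically onto $G_n$. We obtain a homomorphism of algebraic groups $\eta_n:G_n\to{\rm Aut}(\cW)$ such that $\eta_n(s)$ implements $s$. Define the rational $G_n$-module
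$$W_n(\lam)=\Hom(V_\lam,\cB^{\otimes n}).$$

The lattice $\Hom(V_\lam,\cM^{\otimes n})$ in $Z_n(\lam)$ is stable under the operators (\ref{e4}), and its reduction is $W_n(\lam)$. Let $f$ be the reduction of one of these operators and $s$ the corresponding transvection. Then $f$ is a scalar multiple of $\eta_n(s)$. Both have order dividing $p$, so the scalar is $1$. This proves $(C)$.

Under $\eta_n$, the diagonal torus acts on $\cB^{d_1}\otimes\cdots\otimes\cB^{d_n}$ by $z_1^{d_1}\cdots z_n^{d_n}$ times a fixed character. Each $d_j$ has least value $0$ and greatest value $D$, and the set of weights is stable under sign changes. So the weight on this summand is $(d_1-D/2,\ldots,d_n-D/2)$. Its multiplicity in $W_n(\lam)$ is therefore
\begin{equation}\label{e7}
\dim\Hom(V_\lam,\cB^{d_1}\otimes\cdots\otimes\cB^{d_n}).
\end{equation}
Now $(A)$ follows from (\ref{e2}) and Lemma \ref{l3}.

Finally, $\eta_k\otimes\eta_{n-k}$ and the restriction of $\eta_n$ to $G_k\times G_{n-k}$ implement the same elements. So they differ by a character of $G_k\times G_{n-k}$, which must be trivial. Since $\cB^{\otimes k}=\bigoplus_\mu V_\mu\otimes W_k(\mu)$, and similarly for $n-k$, we obtain $(B)$. \hfill$\square$

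\medskip
In the following corollaries, a product of standard twists acts by the corresponding product of the operators (\ref{e4}).

\begin{corol}
For every stable lattice in $Z_n(\lam)$, the composition factors of the reduction are those of the $Sp_{2n}(p)$-module $W_n(\lam)$. In particular, the Torelli group acts unipotently on every such reduction.
\end{corol}

\begin{proof}
Apply $(C)$ and the Brauer--Nesbitt theorem.
\end{proof}

\begin{corol}
Let $\gamma$ be a product of standard twists, and let $z_1^{\pm1},\ldots,z_n^{\pm1}\in P$ be its eigenvalues on homology. Then the trace of $\gamma$ on $Z_n(\lam)$ is congruent modulo $\pi$ to the value at $(z_1,\ldots,z_n)$ of the integral Laurent polynomial in $(A)$.
\end{corol}

\begin{proof}
By $(C)$, the reduction of the trace is the trace on $W_n(\lam)$ of the image of $\gamma$ in $G_n$. This equals the trace of the semisimple part of that image.
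\end{proof}

For $\lam=0$, this trace is the quantum invariant of the mapping torus of $\gamma$ on the closed surface, up to the framing factor. So for every simple gauge group this invariant is determined modulo $\pi$ by the characteristic polynomial of the monodromy modulo $p$.

For example, let $H=PGL_2$ and $p=5$. Then $\cB=\one\oplus\g\oplus\one$. By (\ref{e7}), the weights of $W_3(0)$ are $(\pm1,\pm1,\pm1)$, the permutations of $(\pm1,0,0)$, and $0$, each with multiplicity $1$. So the $15$-dimensional Fibonacci representation in genus $3$ has composition factors of dimensions $14$ and $1$, in agreement with \cite{GM1,GM2}.

In general, $W_n(0)$ has highest weight $(D/2,\ldots,D/2)$ with multiplicity $1$. The modules $W_n(\lam)$ need not be irreducible. Statement $(A)$ determines their composition factors, but for $r>1$ we do not give an explicit list of them.

\end{document}
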